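\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem*{conj*}{Isomorphism Conjecture}
\newtheorem{thmx}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathrm H}
\newcommand{\Hb}{\mathrm H_{\mathrm b}}
\newcommand{\QQ}{\mathrm Q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\conv}{conv}
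\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[The comparison map for semisimple Lie groups]{The comparison map in the bounded cohomology of semisimple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Monod's isomorphism conjecture in degrees at most four for every connected semisimple Lie group with finite center, and we disprove it in degree five for $\SL_n(\C)$, $n\ge3$. Only injectivity can fail, since we show that the comparison map is always surjective. In real rank one, we prove the conjecture in every degree.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of main results}
For a locally compact group $G$, let $\HH^*(G)$ and $\Hb^*(G)$ be its continuous cohomology and its continuous bounded cohomology, with trivial real coefficients. The inclusion of bounded cochains induces the comparison map $c^*:\Hb^*(G)\to\HH^*(G)$. For semisimple Lie groups, the target is known by van Est's theorem, and Monod \cite[Problem A]{Mon06} proposed the following description of the source.

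\begin{conj*}
If $G$ is a connected semisimple Lie group with finite center, then $c^q$ is bijective for all $q$.
\end{conj*}

Burger and Monod \cite{BM99} settled degree two. Later progress has concerned particular families. In degree three, the conjecture was proved for $\SL_n(\R)$ and $\SL_n(\C)$ \cite{BM02,Mon04,BBI}, for real and complex hyperbolic isometry groups \cite{Pie,BS}, and, by De la Cruz Mengual \cite{DM}, for all complex simple groups of classical type. Blatz \cite{Bla} carried the study of classical groups in low degrees further. In degree four, the conjecture was proved for $\SL_2(\R)$ by Hartnick and Ott \cite{HO15}, and for $\SO(n,1)^\circ$ by Bucher and Savini \cite{BS}. Building on \cite{Bla,BS}, Gu, Cheng and Qi \cite{GCQ} recently added $\Sp_{2r}(\C)$ and $\SO_{2r+1}(\C)$. To our knowledge, the full conjecture had not been decided for any non-compact group.

Our first result extends the main theorem of \cite{DM} to all groups, and by one degree.

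\begin{thmx}\label{low}
For every connected semisimple Lie group $G$ with finite center, $c^q$ is an isomorphism for all $q\le4$.
\end{thmx}

For instance, $\Hb^3(G)\cong\R$ and $\Hb^4(G)=0$ for every complex simple $G$, including the exceptional groups. The range in Theorem \ref{low} is optimal.

\begin{thmx}\label{counter}
For every $n\ge3$, the map $c^5:\Hb^5(\SL_n(\C))\to\HH^5(\SL_n(\C))$ is not injective. In particular, the isomorphism conjecture is false.
\end{thmx}

The surjectivity half of the conjecture goes back to Dupont \cite{Dup}. It was known for primary characteristic classes \cite{Gro,Buc}, hence for Hermitian groups \cite{HO12}, and in degrees close to the dimension of the symmetric space \cite{LS,LW}. The obstacle was the Borel classes of $\SL_n(\C)$. Formulas in terms of classical polylogarithms provide bounded cocycles in low weight \cite{Gon95,CGR}, but such a formula is only conjectured in weight five \cite[Conj.~19]{CGR}. We show that this half of the conjecture is true.

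\begin{thmx}\label{onto}
For every connected semisimple Lie group $G$ with finite center, $c^q$ is surjective for all $q$.
\end{thmx}

The smallest group in Theorem \ref{counter} has real rank two. This is optimal as well.

\begin{thmx}\label{rankone}
The isomorphism conjecture holds in every degree if $G$ has real rank one.
\end{thmx}

Thus $\Hb^q(\SL_2(\R))=0$ for all $q\ge3$, and $\Hb^q(\SL_2(\C))=0$ for all $q\ge4$.

\subsection{The role of polylogarithms}
Let $D$ be the Bloch--Wigner dilogarithm. Goncharov \cite{Gon95} observed that the function $D(z)\log|z|$ satisfies the functional equation of the trilogarithm. Evaluated on triple ratios, it gives a $5$-cocycle on $\PP^2(\C)$ with an explicit primitive. These identities, and the passage from points to flags \cite{Gon93}, are his. Our observation in Section \ref{sec:counter} is that the cocycle is bounded, while its primitive has unbounded periods on a family of cycles of bounded norm.

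For Theorem \ref{onto}, we represent the Borel classes by a variant of Goncharov's integrals over projective space \cite{Gon05}. We read these integrals as volumes enclosed by a hypersurface. The area of the hypersurface is controlled by the amoeba estimate of Passare--Rullg\aa rd \cite{PR} and Nisse--Passare \cite{NP}, and an isoperimetric inequality then bounds the volume.

\subsection{Reduction to rank one}
Theorem \ref{low} is proved by induction on the rank, through the action on the join of two copies of the Tits building. Monod \cite{Mon10} used the Tits building in a related way to prove vanishing below twice the rank. The base of the induction is Theorem \ref{rankone}. Its proof is inspired by the aligned cochains of Bucher and Monod \cite{BuM} and by Monod's nerve argument for Euclidean buildings \cite{Mon24}. In a symmetric space, long simplices are only exponentially close to aligned ones. We turn this into a contraction on a complex of weighted cochains.

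\subsection{Outlook}
We do not compute the kernel of $c^q$ for $q\ge5$ in higher rank, and we do not know whether it vanishes for $\SL_3(\R)$. Theorem \ref{onto} concerns cohomology classes. It does not decide whether the particular cocycles that Dupont obtained from geodesic simplices are bounded.

\section{Notation and standing assumptions}

\subsection{Cochains}
Cochains are homogeneous, with coboundary $\delta$. Chains are finite real combinations of tuples, with the $\ell^1$-norm. The symbol $\Alt$ denotes the signed sum over all permutations of the indices, without normalization. We use the following standard facts \cite{BW,Gui,Mon01}.
\begin{enumerate}
\item[(a)] If $H$ is a closed subgroup of a Lie group $G$, the $H$-invariant continuous functions on $G^{\bullet+1}$ compute $\HH^*(H)$, and the bounded ones compute $\Hb^*(H)$. For semisimple $G=H$, one may replace $G^{\bullet+1}$ by the powers of the symmetric space.
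\item[(b)] Dividing by a closed amenable normal subgroup does not change $\Hb^*$, and dividing by a compact one does not change $\HH^*$. In both theories, inner automorphisms act trivially, and restriction to an open normal subgroup of finite index is an isomorphism onto the invariants.
\item[(c)] For semisimple $G$, the algebra $\HH^*(G)$ is the algebra of invariant forms on the symmetric space, and hence the cohomology of its compact dual. The form attached to a smooth cocycle is obtained by differentiating along the diagonal.
\end{enumerate}

\subsection{Standing assumptions}
By (b), our statements depend only on the Lie algebra of $G$. We therefore take $G$ to be the group of real points of a simply connected semisimple algebraic group; such a group is connected. We write $K$ for a maximal compact subgroup, $\fg=\mathfrak k\oplus\fp$ for the Cartan decomposition, $\theta$ for the Cartan involution, and $X=G/K$. We fix a torsion-free cocompact lattice $\Gamma<G$ \cite{Bor}. The group $G$ with the discrete topology is $G^\delta$.

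\subsection{Quasi-cocycles}
For a locally compact group $H$, let $\QQ^*(H)$ be the cohomology of the complex of invariant continuous cochains modulo the bounded ones. There are natural exact sequences
\begin{equation}\label{Qseq}
0\to\coker c^q\to\QQ^q(H)\to\ker c^{q+1}\to0.
\end{equation}
The next lemma frees us from measurability questions.

\begin{lem}\label{transfer}
The maps $\Hb^*(G)\to\Hb^*(G^\delta)$ and $\QQ^*(G)\to\QQ^*(G^\delta)$ are injective. A class in $\HH^*(G)$ is bounded if its restriction to $\Gamma$ is bounded.
\end{lem}

\begin{proof}
Averaging over $\Gamma\backslash G$ retracts the $\Gamma$-invariant continuous cochains on $G$ onto the $G$-invariant ones, and it preserves boundedness. By (a) and the five lemma, this gives compatible left inverses to the restriction to $\Gamma$ in all three theories. That restriction factors through $G^\delta$.
\end{proof}

\section{Proof of Theorem \ref{counter}}\label{sec:counter}

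\subsection{The triple ratio}
For pairwise independent vectors $u_0,\dots,u_3$ in a complex plane, put
\[
\Vol(u_0,\dots,u_3)=D\left(\frac{\det(u_0,u_2)\det(u_1,u_3)}{\det(u_0,u_3)\det(u_1,u_2)}\right).
\]
This is the hyperbolic volume cocycle, which is bounded and alternating. The function $D$ is continuous on $\PP^1(\C)$ and vanishes at $0,1,\infty$. It satisfies $D(1/z)=-D(z)$, and $D(z)=O(|z|\,|\log|z||)$ near $0$. Hence \emph{the function $D(z)\log|z|$ is bounded}.

Let $v_0,v_1,\dots$ be generic vectors in a three-dimensional complex vector space with a volume form. We write $[ijk]=\det(v_i,v_j,v_k)$ and $\ell_{ijk}=\log|[ijk]|$. We let $D(i|jklm)$ be the value of $\Vol$ on the images of $v_j,v_k,v_l,v_m$ modulo $v_i$. Given five vectors, let $D_i=D(i|0\cdots\hat\imath\cdots4)$. The five corresponding points lie on a conic, and projection from any one of them identifies the conic with $\PP^1(\C)$. The cocycle identity for $\Vol$ therefore gives
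\begin{equation}\label{conic}
\sum_{i=0}^4(-1)^iD_i=0.
\end{equation}
Define
\begin{equation}\label{deff}
f(v_0,\dots,v_4)=\sum_{i=0}^4(-1)^iD_i\sum_{S\ni i}\ell_S=\frac14\Alt\big(D(0|1234)\,\ell_{012}\big),
\end{equation}
where $S$ runs over three-element subsets of $\{0,\dots,4\}$. Each $i$ lies in six such sets. So, by \eqref{conic}, adding a common constant to all the $\ell_S$ does not change $f$. In particular, $f$ is independent of the volume form and invariant under linear isomorphisms.

The following identity is due to Goncharov; see \cite{Gon95}. We include a proof, as it is essential that the constant be non-zero.

\begin{prop}\label{triple}
Let $\rho=\dfrac{[012][135][304]}{[015][134][302]}$. Then $\delta f=\frac1{30}\Alt\big(D(\rho)\log|\rho|\big)$. In particular, $\delta f$ is bounded.
\end{prop}

\begin{proof}
All alternations below are over the six indices $0,\dots,5$. Set
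\[
A=\Alt\big(D(3|0124)\,\ell_{012}\big),\qquad B=\Alt\big(D(0|1234)\,\ell_{012}\big).
\]
Then $B=-4\,\delta f$ by \eqref{deff}. Multiplying \eqref{conic} by $\ell_{012}$ and alternating gives $3B=2A$.

The even permutations $(0\,1\,3)(2\,5\,4)$ and $(1\,3)(4\,5)$ send $\rho$ to $\rho$ and to $1/\rho$, respectively. Together they permute the six brackets in $\rho$ transitively, up to sign, and the second exchanges numerator and denominator. Hence
\begin{equation}\label{six}
\Alt\big(D(\rho)\log|\rho|\big)=6\Alt\big(D(\rho)\,\ell_{012}\big).
\end{equation}
The vector $v_p=[015]v_2-[215]v_0=[025]v_1-[021]v_5$ represents the intersection point of the lines $02$ and $15$. Since $[31p]=[012][315]$ and $[30p]=[015][302]$, we have $D(\rho)=D(3|10p4)$. The cocycle identity for the points $1,0,2,p,4$ seen from $3$ reads
\[
D(3|10p4)-D(3|12p4)=D(3|1024)-D(3|102p)-D(3|02p4).
\]
The two terms on the left are exchanged by $(0\,2)$. Projecting onto the line $02$ shows that $D(3|102p)=D(1|3025)$, and that $D(3|02p4)$ is invariant under $(3\,4)$. Multiply by $\ell_{012}$ and alternate. The last term drops out, and we obtain
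\[
2\Alt\big(D(\rho)\,\ell_{012}\big)=-A-B=-\tfrac52B=10\,\delta f.
\]
Now apply \eqref{six}.
\end{proof}

\subsection{A quasi-cocycle on $\GL_n(\C)$}
Let $n\ge3$. A \emph{frame} is a basis $v=(v^1,\dots,v^n)$ of $\C^n$. Given generic frames $v_0,\dots,v_k$ and a tuple $J=(j_0,\dots,j_k)$ of non-negative integers with sum $|J|<n$, let $W_J$ be the span of the vectors $v_i^s$ with $s\le j_i$. Let $v_J$ be the tuple $(v_0^{j_0+1},\dots,v_k^{j_k+1})$ in $\C^n/W_J$. Put
\[
\tilde f(v_0,\dots,v_4)=\sum_{|J|=n-3}f(v_J).
\]

\begin{lem}\label{frames}
For six generic frames, $\delta\tilde f(v_0,\dots,v_5)=\sum_{|J|=n-3}\delta f(v_J)$.
\end{lem}

\begin{proof}
Expand the right-hand side into faces. The terms in which the omitted index $i$ has $j_i=0$ add up to $\delta\tilde f$. If $j_i\ge1$, let $J'$ be obtained by lowering $j_i$ by one. The $i$-th face of $v_J$ is then the projection of $v_{J'}$ from its $i$-th vector. For fixed $J'$, write $v_{J'}=(u_0,\dots,u_5)$, a tuple in a four-dimensional space. By \eqref{deff}, the signed sum over $i$ of these terms is
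\[
\tfrac14\Alt\Big(\Vol\big(u_2,u_3,u_4,u_5\bmod\langle u_0,u_1\rangle\big)\log|\det(u_0,u_1,u_2,u_3)|\Big).
\]
This vanishes, because the expression being alternated is symmetric in $u_0$ and $u_1$.
\end{proof}

Let $w_0,w_1,\dots$ be independent random frames, each made of independent standard complex Gaussian vectors. Define
\[
F(g_0,\dots,g_4)=\E\,\tilde f(g_0w_0,\dots,g_4w_4),\qquad g_i\in\GL_n(\C).
\]
We give $\C^n/W_J$ the volume form determined by the chosen basis of $W_J$. Each $\ell_S$ is then the logarithm of the modulus of the determinant of $n$ independent Gaussian vectors, so it is integrable. By dominated convergence applied to the Gaussian densities, $F$ is continuous. It is also invariant. Proposition \ref{triple} and Lemma \ref{frames} show that $\delta F$ is bounded. Thus $\delta F$ defines a class in the kernel of $c^5$ for $\SL_n(\C)$, and it remains to see that this class is non-zero.

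\subsection{Unbounded periods}
For $N\ge2$, apply the same notation to frames of $\C^N$ and put
\[
B_N(g_0,\dots,g_3)=\sum_{|J|=N-2}\E\Vol\big((g_0w_0,\dots,g_3w_3)_J\big).
\]
This is the average over flags of the volume cocycle of \cite{Gon93,BBI}, so it represents the bounded Borel class of $\GL_N(\C)$. By \cite[Thm.~2]{BBI}, these classes are compatible under the upper-left inclusions. For $N=2$ one obtains the hyperbolic volume class.

Fix a $3$-cycle $z$ of the discrete group $\SL_2(\C)$ that comes from the fundamental class of a closed hyperbolic $3$-manifold. We embed $\SL_2(\C)$ in the upper-left corner. Then the number $\mathsf v=B_N(z)$ is non-zero and independent of $N$.

If $t\in\GL_n(\C)$ centralizes $\SL_2(\C)$, let $z\times t$ be obtained by applying the operator
\begin{equation}\label{prism}
(g_0,\dots,g_3)\longmapsto\sum_{j=0}^3(-1)^j(g_0,\dots,g_j,tg_j,\dots,tg_3)
\end{equation}
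to $z$. Its norm is at most $4\|z\|_1$. It is a cycle of $\GL_n(\C)$, and a cycle of $\SL_n(\C)$ when $\det t=1$. Put $P(t)=F(z\times t)$. The cross product of $z$ with the $2$-simplex $(1,s,st)$ has norm at most $10\|z\|_1$, and its boundary is $\pm(z\times s+z\times t-z\times st)$. Hence
\begin{equation}\label{qm}
|P(st)-P(s)-P(t)|\le10\,\|z\|_1\|\delta F\|_\infty.
\end{equation}
In the $j$-th term of \eqref{prism}, we call the positions $j+1,\dots,4$ \emph{moved}.

\begin{lem}\label{scalar}
For $\lambda>0$, we have $P(\lambda\cdot1)=P(1)-3(n-2)\,\mathsf v\log\lambda$.
\end{lem}

\begin{proof}
Scaling the moved frames by $\lambda$ leaves the $D_i$ unchanged. Up to a term independent of $S$, it adds $\log\lambda$ to $\ell_S$ once for each moved position in $S$. Among the six sets $S\ni i$, every other position occurs three times. By \eqref{conic}, the number $f(v_J)$ therefore changes by
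\[
3\log\lambda\sum_{i>j}(-1)^iD_i.
\]
We may compute the $D_i$ at $\lambda=1$, where the frames in positions $j$ and $j+1$ have the same law. If $i>j+1$, then $D_i$ is alternating in two vectors that are exchangeable given all the others, so $\E D_i=0$.

If $i=j+1$, then $\E D_i$ is the summand of $B_n(g_0,\dots,g_3)$ indexed by the tuple $J'$ obtained from $J$ by merging the entries $j_j,j_{j+1}$ into $j'_j=j_j+j_{j+1}+1$. Each $J'$ with $|J'|=n-2$ arises $j'_j$ times. The sign is $(-1)^j(-1)^{j+1}=-1$, and $\sum_jj'_j=n-2$. The total change is thus $-3(n-2)B_n(z)\log\lambda$.
\end{proof}

\begin{lem}\label{diagonal}
For $t_T=\diag(1,\dots,1,T)$, we have $P(t_T)/\log T\to-3\mathsf v$ as $T\to+\infty$.
\end{lem}

\begin{proof}
Fix $j$ and $J$. If the determinant that defines $\ell_S$ involves no moved vector, it does not depend on $T$. Otherwise, expand it along the last row. Given the other rows, it is a centered complex Gaussian of variance $T^2a+b$, where $a>0$ and $b\ge0$ are sums of squared moduli of cofactors. Both $\log a$ and $\log(a+b)$ are integrable, so $\ell_S/\log T\to1$ in $L^1$.

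Subtract $\log T$ from every $\ell_S$. We find that, up to an error tending to zero in $L^1$,
\[
\frac{f(v_J)}{\log T}=-\sum_i(-1)^i\nu_iD_i,
\]
where $\nu_i$ counts the sets $S\ni i$ whose determinant involves no moved vector. All $\nu_i$ vanish unless $j\ge2$ and $J$ is supported on the positions $0,\dots,j$. In that case $W_J$ is independent of $T$, and almost surely the moved vectors converge projectively to the last basis vector $e_n$.

If $j=2$, only $D_0,D_1,D_2$ occur. They tend to zero, since the points in positions $3$ and $4$ collide. If $j=3$, then $\nu_i=3$ for $i\le3$ and $\nu_4=0$, so the sum equals $3D_4$ by \eqref{conic}. The limit of $D_4$ is the value of $\Vol$ on the first four vectors modulo $W_J+\C e_n$. Take expectations and sum over $|J|=n-3=(n-1)-2$. This gives $3B_{n-1}(g_0,\dots,g_3)$, which enters \eqref{prism} with the sign $(-1)^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
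Let $s_T=T^{-1/n}t_T\in\SL_n(\C)$. By \eqref{qm} and the two lemmas,
\[
\lim_{T\to+\infty}\frac{F(z\times s_T)}{\log T}=\frac{3(n-2)}n\,\mathsf v-3\mathsf v=-\frac{6\mathsf v}n\ne0.
\]
Suppose that $\delta F=\delta F'$ on $\SL_n(\C)$, with $F'$ invariant, continuous and bounded. By (c), $\HH^4(\SL_n(\C))=\HH^4(\SU(n);\R)=0$, so $F-F'$ is a coboundary. Then $|F(z\times s_T)|=|F'(z\times s_T)|\le4\|z\|_1\|F'\|_\infty$ for all $T$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{onto}}

\subsection{An isoperimetric estimate}
Let $u=\log\|\cdot\|$ for a Hermitian norm on a complex vector space. Let $l$ be the centered complex Gaussian linear form with $\E|l(x)|^2=\|x\|^2$. Then
\begin{equation}\label{gauss}
u=\E\log|l|+\mathrm{const},\qquad du=\E\,d\log|l|.
\end{equation}

\begin{prop}\label{isop}
Let $m\ge1$, let $u_0,\dots,u_{2m+1}$ be logarithms of Hermitian norms on $\C^{m+1}$, and put $a_i=u_i-u_0\in C^\infty(\PP^m(\C))$. Then
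\[
\Big|\int_{\PP^m(\C)}a_1\,da_2\wedge\dots\wedge da_{2m+1}\Big|\le\pi^{2m+1}.
\]
\end{prop}

\begin{proof}
Put $k=2m$. We first recall the amoeba estimate \cite{PR,NP}. If $l_0,\dots,l_k$ are non-zero linear forms and $f_i=l_i/l_0$, then
\begin{equation}\label{amoeba}
\int_{\PP^m(\C)}\big|d\log|f_1|\wedge\dots\wedge d\log|f_k|\big|\le\pi^k.
\end{equation}
Indeed, multiplication by $\sqrt{-1}$ has real determinant one on tangent spaces, so the form equals $d\arg f_1\wedge\dots\wedge d\arg f_k$. In the chart $l_0=1$, each fiber of the map $(\arg f_i)_i$ to $(\R/\pi\mathbb Z)^k$ is open in a real affine subspace. It therefore contains at most one regular point, and the area formula gives \eqref{amoeba}.

Now let $\phi=(a_1,\dots,a_{k+1}):\PP^m(\C)\to\R^{k+1}$, and let $p_j:\R^{k+1}\to\R^k$ omit the $j$-th coordinate. The Jacobian form $\bigwedge_{i\ne j}(du_i-du_0)$ of $p_j\phi$ is a signed sum of wedge products of distinct $du_i$. By \eqref{gauss}, it is the expectation of $\bigwedge_{i\ne j}d\log|l_i/l_0|$, where the $l_i$ are independent Gaussian forms. Let $n_j(y)$ be the number of preimages of $y$ under $p_j\phi$. The area formula and \eqref{amoeba} yield $\int_{\R^k}n_j\le\pi^k$.

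Let $\nu(x)\in\mathbb Z$ be the winding number of $\phi$ around a point $x$ outside its image. By Stokes' theorem, the integral in the statement is $\pm\int\nu(x)\,dx$. Counting intersections with a ray parallel to the $j$-th axis gives $|\nu(x)|\le n_j(p_jx)$ for almost every $x$. As $\nu$ is integer-valued, the Loomis--Whitney inequality gives
\[
\int|\nu|\le\int|\nu|^{\frac{k+1}k}\le\int\prod_{j=1}^{k+1}n_j(p_jx)^{1/k}\,dx\le\prod_{j=1}^{k+1}\Big(\int n_j\Big)^{1/k}\le\pi^{k+1}.\qedhere
\]
\end{proof}

\subsection{Bounded cocycles for the Borel classes}
Let $1\le m\le N-1$. The Borel class of degree $2m+1$ of $\SL_N(\C)$ is, up to normalization, the invariant form given on traceless Hermitian matrices by
\[
\tau_m(A_1,\dots,A_{2m+1})=(\sqrt{-1})^m\Alt\tr(A_1\cdots A_{2m+1}).
\]

\begin{prop}\label{borel}
The class $\tau_m\in\HH^{2m+1}(\SL_N(\C))$ is bounded.
\end{prop}

\begin{proof}
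Put $M=\PP^{N-1}(\C)$ and $e=N-1-m$. Let $\mathcal H$ be the space of smooth functions $u$ on $\C^N\smallsetminus\{0\}$ with $u(\lambda x)=u(x)+\log|\lambda|$. It is an affine space over $C^\infty(M)$. Each $u$ defines a closed $(1,1)$-form $\omega_u=dd^cu$ on $M$, where $d^c$ is normalized so that $\omega_u$ has integral one on lines. Define
\[
\Theta_u(a_1,\dots,a_{2m+1})=\int_Ma_1\,da_2\wedge\dots\wedge da_{2m+1}\wedge\omega_u^e.
\]
Integration by parts shows that this is alternating. So $\Theta$ is an $\SL_N(\C)$-invariant differential form on $\mathcal H$.

\emph{The form $\Theta$ is closed.} This is clear if $e=0$. Otherwise, integration by parts gives
\[
d\Theta_u(a_0,\dots,a_{2m+1})=e\int_M\Big(\sum_jda_0\wedge\dots\wedge d^ca_j\wedge\dots\wedge da_{2m+1}\Big)\wedge\omega_u^{e-1}.
\]
The sum is the image of $da_0\wedge\dots\wedge da_{2m+1}$ under a derivation that acts on $(p,q)$-forms by a multiple of $p-q$. Only its $(m+1,m+1)$-component contributes to the integral, and that component is zero.

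By Stokes' theorem, the integral $\Phi(u_0,\dots,u_{2m+1})$ of $\Theta$ over the affine simplex with vertices $u_i$ is an invariant cocycle. The symmetric space of $\SL_N(\C)$ maps equivariantly to $\mathcal H$ by $g\mapsto\log\|g^{-1}\cdot\|$. We pull $\Phi$ back to a smooth cocycle on it.

\emph{This cocycle is bounded.} With $a_i=u_i-u_0$, its value is the integral over the standard simplex of
\[
\int_Ma_1\,da_2\wedge\dots\wedge da_{2m+1}\wedge\Big(\sum_it_i\,\omega_{u_i}\Big)^e.
\]
By \eqref{gauss} and the Poincar\'e--Lelong formula, $\sum t_i\omega_{u_i}$ is the expected current of integration over a random hyperplane. The same holds after restriction to any linear subspace. Applying this $e$ times, we see that the last integral is an average of integrals of $a_1\,da_2\wedge\dots\wedge da_{2m+1}$ over $m$-dimensional projective subspaces. Proposition \ref{isop} gives $|\Phi|\le\pi^{2m+1}/(2m+1)!$.

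\emph{Its class is a non-zero multiple of $\tau_m$.} Write $\doteq$ for equality up to a non-zero constant depending only on $N$ and $m$. By (c), the class is given by the pullback of $\Theta$. At the base point, $\omega=\omega_u$ is the Fubini--Study form, and a Hermitian matrix $A$ corresponds to the function $-a_A$, where $a_A(x)=\langle Ax,x\rangle/\langle x,x\rangle$. The Poisson bracket of $\omega$ satisfies $\{a_A,a_B\}\doteq a_{[A,B]}$ and
\[
da_2\wedge\dots\wedge da_{2m+1}\wedge\omega^e\doteq\Alt\big(\{a_2,a_3\}\cdots\{a_{2m},a_{2m+1}\}\big)\,\omega^{N-1}.
\]
Put $C_0=A_1$ and $C_k=[A_{2k},A_{2k+1}]$. Since $\Theta$ is alternating, its pullback is
\[
\doteq\Alt\int_Ma_{C_0}\cdots a_{C_m}\,\omega^{N-1}\doteq\Alt\sum_{\sigma}\ \prod_{(k_1\dots k_s)}\tr(C_{k_1}\cdots C_{k_s}).
\]
Here $\Alt$ acts on the $A_i$, the sum is over the permutations $\sigma$ of $\{0,\dots,m\}$, and the product is over the cycles of $\sigma$. The second equality holds because, by Schur's lemma, the average of $(xx^*)^{\otimes(m+1)}$ over unit vectors is a multiple of the symmetrizer.

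The alternated trace of a product of an even number of matrices vanishes. So only the $(m+1)$-cycles contribute, and each of them contributes $2^m\Alt\tr(A_1\cdots A_{2m+1})$.
\end{proof}

\subsection{End of proof of Theorem \ref{onto}}
Let $U$ be the simply connected compact form of $G$, so that $\HH^*(G)=\HH^*(U/K;\R)$. Let $\mathcal C$ be the subalgebra of characteristic classes of the bundle $U\to U/K$. Let $\mathcal P$ be the space of primitive classes $x\in\HH^*(U;\R)$ with $\theta^*x=-x$. We use Cartan's theorem on symmetric spaces \cite[Ch.~X--XI]{GHV}: the pullback $\HH^*(U/K;\R)\to\HH^*(U;\R)$ has image $\Lambda\mathcal P$, and its kernel is the ideal generated by $\mathcal C^{>0}$. Hence $\HH^*(G)$ is generated by $\mathcal C$ and any lift of $\mathcal P$. Products of bounded classes are bounded, so it suffices to treat these generators.

A class in $\mathcal C$ corresponds to a Chern--Weil form of the bundle $G\to X$. Its restriction to $\Gamma$ is a characteristic class of the $K$-bundle $\Gamma\backslash G\to\Gamma\backslash X$, which is a reduction of the flat $G$-bundle. Gromov's theorem \cite{Gro,Buc} states that, for a real algebraic group $G$, every class in the image of $\HH^*(BG;\R)\to\HH^*(G^\delta)$ is bounded. By Lemma \ref{transfer}, the classes in $\mathcal C$ are bounded, as already observed in \cite{HO12}.

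Now regard $x\in\mathcal P$ as a bi-invariant form, and pull it back along the map $U/K\to U$, $uK\mapsto u\theta(u)^{-1}$. The result lifts $x-\theta^*x=2x$. It is an invariant form, and its value at the base point is a non-zero multiple of the restriction of $x$ to $\sqrt{-1}\,\fp$.

Primitive forms are transgressions of invariant polynomials. These polynomials are spanned by the functions $A\mapsto\tr\varrho(A)^{m+1}$, where $\varrho$ is a finite-dimensional representation \cite[Ch.~VIII, \S8.3]{Bou}. So, over $\C$, the form $x$ is a combination of the forms $\Alt\tr(\varrho(A_1)\cdots\varrho(A_{2m+1}))$. We may assume that $\varrho$ is unitary on $U$ and, after adding trivial summands, that its dimension $N$ exceeds $m$. The restriction of such a form to $\fp$ is then a multiple of the pullback of $\tau_m$ along $\varrho:G\to\SL_N(\C)$. It is bounded by Proposition \ref{borel}. \qed

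\section{Proof of Theorem \ref{rankone}}

In this section $G$ has real rank one, and $X$ is scaled to have sectional curvature at most $-1$. A \emph{$k$-simplex} is a tuple $\sigma=(x_0,\dots,x_k)\in X^{k+1}$. Its closed convex hull is $\conv\sigma$, and its \emph{width} is
\[
w(\sigma)=\min\Big\{1,\ \min_L\max_id(x_i,L)\Big\},
\]
where $L$ runs over geodesic lines. We call $\sigma$ \emph{aligned} if $w(\sigma)=0$. Balls and tubes around lines are convex. Hence a simplex with vertices in $\conv\sigma$ has width and diameter at most those of $\sigma$.

\subsection{Convex hulls}

\begin{lem}\label{hull}
Let $h\ge0$ be a continuous function on $X$ such that $h''\ge h$, in the sense of distributions, along unit speed geodesics. Then $h(x)\le\sum_ih(x_i)e^{-d(x,x_i)}$ for all $x\in\conv\sigma$.
\end{lem}

\begin{proof}
Distance functions are convex and $1$-Lipschitz, so $(e^{-d(\cdot,x_i)})''\le e^{-d(\cdot,x_i)}$. The difference $u$ of the two sides of the claimed inequality thus satisfies $u''\ge u$. It is convex on every segment where it is positive. Therefore the closed set $\{u\le0\}$ is convex, and it contains every $x_i$.
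\end{proof}

By Hessian comparison, the lemma applies to $\cosh d(\cdot,x_0)$ and to $\sinh d(\cdot,L)$.

\begin{lem}\label{cover}
For every $k$ and $\varepsilon>0$, there is $R>0$ with the following property. The hull of any $k$-simplex $\sigma$ is the union of at most $(k+2)^2$ compact convex sets, each of which has diameter at most $R$ or lies within distance $\varepsilon w(\sigma)$ of a line.
\end{lem}

\begin{proof}
The constants $C,C'$ below depend only on $k$. If $w(\sigma)<1$, let $\mathcal L$ consist of one line that realizes the width. If $w(\sigma)=1$, let $\mathcal L$ consist of the lines joining $x_0$ to the points $x_i\ne x_0$.

Every $x\in\conv\sigma$ lies within distance $C$ of some $L\in\mathcal L$. This is clear in the first case. In the second case, Lemma \ref{hull} for $\cosh d(\cdot,x_0)$ provides an index $i$ with
\[
d(x_0,x)+d(x,x_i)-d(x_0,x_i)\le\log(2k+2),
\]
and the claim follows from Gromov hyperbolicity.

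For such $x$ and $L$, let $p_j$ be the projection of $x_j$ to $L$. Hyperbolicity also gives $d(x,x_j)\ge d(x,p_j)+d(x_j,L)-C'$. In both cases, $e^{-d(x_j,L)}\sinh d(x_j,L)\le w(\sigma)$. So Lemma \ref{hull} for $\sinh d(\cdot,L)$ yields
\[
d(x,L)\le e^{C'}w(\sigma)\sum_je^{-d(x,p_j)}.
\]
Choose $R$ with $(k+1)e^{C'-R/2}\le\varepsilon$. Then $\conv\sigma$ is covered by its intersections with the closed tubes of radius $\varepsilon w(\sigma)$ around the lines $L\in\mathcal L$ and with the closed balls of radius $R/2$ around the corresponding points $p_j$.
\end{proof}

\subsection{A contraction}
For a family $\mathcal U$ of subsets of $X$, let $C_*(\mathcal U)$ be the augmented chain complex spanned by the simplices that lie in a single member of $\mathcal U$.

\begin{lem}\label{nerve}
Suppose that $\mathcal U$ consists of at most $N$ compact convex sets, with convex union. Then every $j$-cycle $z$ of $C_*(\mathcal U)$ bounds a chain of $C_*(\mathcal U)$ of norm at most $C(j,N)\|z\|_1$.
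\end{lem}

\begin{proof}
The complex is the union of the full simplices on the members of $\mathcal U$, so it has the homology of the nerve of $\mathcal U$. All non-empty intersections of members are compact and convex. By the nerve theorem for finite closed covers, the nerve is acyclic.

Call two points equivalent if they belong to the same members of $\mathcal U$, and send each point to a chosen representative of its class. The resulting chain map is homotopic to the identity in $C_*(\mathcal U)$, through a prism operator of norm at most $j+1$ in degree $j$. Its image is an acyclic complex on at most $2^N$ vertices, and there are only finitely many possibilities for that complex.
\end{proof}

\begin{prop}\label{contract}
For every $n\ge1$, there is $R>0$ with the following property. Let $\varphi$ be a $G$-invariant $n$-cocycle on $X$, not necessarily measurable, with $|\varphi|\le Cw$ for some $C$. If $\varphi$ vanishes on the simplices of diameter at most $R$, then it is the coboundary of a bounded $G$-invariant function.
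\end{prop}

\begin{proof}
Fix $\varepsilon>0$, and take $R$ from Lemma \ref{cover} for all $k\le n$. The stabilizer of $\sigma$ in $G$ fixes $\conv\sigma$ pointwise. Any choice of subsets or chains in $\conv\sigma$ can therefore be made equivariantly, one orbit at a time.

Choose covers as in Lemma \ref{cover} in this way, and let $\mathcal U(\sigma)$ be the union of the covers chosen for $\sigma$ and for all its faces. This family covers $\conv\sigma$, and its cardinality is bounded in terms of $n$ only. Each member has diameter at most $R$ or lies within $\varepsilon w(\sigma)$ of a line.

We define equivariant operators $T$ and $H$ on chains of degree at most $n$, by induction. On points, $T=\id$ and $H=0$. For a simplex $\sigma$ of positive degree, $T\partial\sigma$ is a cycle of $C_*(\mathcal U(\sigma))$. Let $T\sigma$ be a filling given by Lemma \ref{nerve}. Let $H\sigma$ be the cone from $x_0$ over the cycle $\sigma-T\sigma-H\partial\sigma$. Then
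\[
\id-T=\partial H+H\partial.
\]
The chains $T\sigma$ and $H\sigma$ are supported in $\conv\sigma$, and their norms are bounded by a constant $C_n$ that is \emph{independent of $\varepsilon$}. We now fix $\varepsilon=1/(2C_n)$.

Let $\varphi$ be as in the statement. Every simplex of $T\sigma$ has diameter at most $R$ or width at most $\varepsilon w(\sigma)$. Hence $|\varphi\circ T|\le\frac12Cw$. Moreover, $\varphi\circ T=\varphi-\delta(\varphi\circ H)$ is again a cocycle, and it vanishes on simplices of diameter at most $R$. Iterating, we obtain $|\varphi\circ T^j|\le2^{-j}Cw$. Therefore
\[
\varphi=\delta\sum_{j\ge0}\varphi\circ T^j\circ H,
\]
where the series converges uniformly to a bounded invariant function.
\end{proof}

\subsection{End of proof of Theorem \ref{rankone}}
By Theorem \ref{onto}, only injectivity is at issue, and it is trivial in degrees $0$ and $1$. Let $n\ge2$, and let $\varphi=\delta\psi$ be a bounded $n$-cocycle on $X$, where $\psi$ is invariant and continuous. Convolution in each variable with a smooth, compactly supported radial probability kernel is homotopic to the identity, both on continuous and on bounded continuous invariant cochains. So we may assume that $\psi$ is smooth and that $\varphi$ is Lipschitz.

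We first arrange that $\psi$ vanishes on aligned simplices. Identify a line of $X$ with $\R$. The group $G$ is transitive on lines, and the stabilizer of our line induces the solvable group $E=\Isom(\R)$. Averaging $\varphi|_{\R^{n+1}}$ in the first variable with an $E$-invariant mean gives a bounded, Lipschitz, $E$-invariant primitive $\beta$ on $\R^n$. Then $\psi-\beta$ is a locally Lipschitz invariant $(n-1)$-cocycle on $\R$. Since $\HH^{n-1}(E)=0$, it equals $\delta\gamma$ for some invariant continuous $\gamma$. We may take $\gamma$ to be locally Lipschitz, because the convolution homotopy on $\R$ preserves that property.

A finite configuration on a line is determined up to isometry by its mutual distances, in a Lipschitz manner: measure positions from an extreme point. Thus $E\backslash\R^j$ is bi-Lipschitz equivalent to the closed set of aligned tuples in the proper metric space $G\backslash X^j$. By McShane's extension theorem and a partition of unity, $\beta$ extends to a bounded Lipschitz $G$-invariant function, and $\gamma$ extends to a locally Lipschitz one. Replace $\psi$ by $\psi-\beta-\delta\gamma$ and $\varphi$ by $\varphi-\delta\beta$. This does not change the bounded class of $\varphi$.

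Both functions now vanish on aligned simplices. Since $\varphi$ is bounded and Lipschitz, $|\varphi|\le Cw$. Take $R$ from Proposition \ref{contract}. Let $\psi_0$ be equal to $\psi$ on simplices of diameter at most $R$, and zero elsewhere. Those simplices form a compact set modulo $G$, on which $\psi$ is Lipschitz, so $|\psi_0|\le C'w$. Proposition \ref{contract} applies to $\varphi-\delta\psi_0$. Hence $\varphi$ has a bounded invariant primitive, and its class vanishes in $\Hb^n(G^\delta)$. By Lemma \ref{transfer}, it vanishes in $\Hb^n(G)$. \qed

\section{Proof of Theorem \ref{low}}

By \eqref{Qseq} and Theorem \ref{onto}, it suffices to prove that $\QQ^q(G)=0$ for $q\le3$. We argue by induction on the real rank $r$. The case $r=0$ is trivial, and $r=1$ is Theorem \ref{rankone}. From now on, $r\ge2$ and Theorem \ref{low} is assumed in smaller rank.

Let $\fa\subset\fp$ be maximal abelian, let $A=\exp\fa$, and let $W$ be the Weyl group. Roots are restricted roots, and $\beta^\vee$ is the coroot of $\beta$. A form that is invariant under the reflection $s_\beta$ is annihilated by contraction with $\beta^\vee$, and conversely. So, for a subgroup $W'\le W$ generated by reflections,
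\begin{equation}\label{steinberg}
(\Lambda^q\fa^*)^{W'}=\Lambda^q\big((\fa^*)^{W'}\big).
\end{equation}
In particular, $(\Lambda^q\fa^*)^W=0$ for $q\ge1$.

\subsection{The doubled building}
Let $\Delta$ be the Tits building of $G$. Its standard apartment $\Sigma$ is the unit sphere of $\fa$, cut by the root hyperplanes. We consider the join $Y=\Delta*\Delta$. Its simplices are the pairs $y=(\sigma,\tau)$ of simplices of $\Delta$, not both empty. The group $G$ preserves the types of vertices. By the Bruhat decomposition, each $G$-orbit of simplices meets $\Sigma*\Sigma\cong S^{2r-1}$ in exactly one $W$-orbit.

\begin{lem}\label{building}
The augmented chain complex of $Y$ has an $\ell^1$-bounded contracting homotopy in degrees at most $2r-2$.
\end{lem}

\begin{proof}
Fix a chamber of $\Delta$. For a simplex $\sigma$, possibly empty, let $Z(\sigma)$ be the intersection of all apartments that contain $\sigma$ and this chamber. It increases with $\sigma$. It is a convex chamber subcomplex of an apartment, so it is either that whole sphere or contractible \cite[Ch.~3--4]{AB}. Thus it has bounded size and no reduced homology below degree $r-1$.

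For $\dim\sigma\le r-2$, define $h\sigma$ inductively as a filling of $\sigma-h\partial\sigma$ in $Z(\sigma)$, of uniformly bounded norm. Put $h=0$ in degree $r-1$. Then $\pi=\id-\partial h-h\partial$ is a bounded chain map that vanishes below the top degree.

The augmented complex of $Y$ is the shifted tensor square of that of $\Delta$. With the usual signs, $h\otimes1+\pi\otimes h$ is a bounded homotopy from the identity to $\pi\otimes\pi$. The latter vanishes below degree $2r-1$.
\end{proof}

Let $y=(\sigma,\tau)$ be a simplex of $\Sigma*\Sigma$. Its stabilizer $W_y\le W$ is generated by reflections. Let $\fa_y\ne0$ be the fixed space of $W_y$, and identify $\fa_y^*$ with $(\fa^*)^{W_y}$. The stabilizer $G_y$ is an intersection of two parabolic subgroups. By \cite[\S4]{BT}, it has the form
\[
G_y=(M_y\times\exp\fa_y)\ltimes U_y.
\]
Here $M_y\times\exp\fa_y$ is the centralizer of $\fa_y$. The group $M_y$ has finitely many components, and $M_y^\circ$ is reductive with compact center and real rank less than $r$. The group $U_y$ is unipotent. Its roots are those that are non-negative on $\sigma$ and on $\tau$ and do not vanish on both.

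\begin{lem}\label{stabilizer}
We have $\QQ^0(G_y)=0$, $\QQ^q(G_y)=\Lambda^q\fa_y^*$ for $q=1,2$, and
\[
\QQ^3(G_y)=\Lambda^3\fa_y^*\oplus\big(\HH^2(M_y)\otimes\fa_y^*\big).
\]
The component in $\Lambda^q\fa_y^*\subset\Lambda^q\fa^*=\QQ^q(A)$ is given by restriction to $A$.
\end{lem}

\begin{proof}
The sum of interior points of $\sigma$ and $\tau$ is an element of $\fa_y$ on which all roots of $U_y$ are positive. It is central in the Levi subalgebra and acts invertibly on the positive-degree cohomology of the Lie algebra of $U_y$. The van Est theorem, the Hochschild--Serre spectral sequence and the K\"unneth formula therefore give
\[
\HH^*(G_y)=\HH^*(M_y)\otimes\Lambda\fa_y^*.
\]
On the other hand, $\Hb^*(G_y)=\Hb^*(M_y)$ by (b). By induction and (b), the comparison map of $M_y$ is bijective in degrees at most four. Now use \eqref{Qseq} and $\HH^1(M_y)=0$. For the last assertion, the classes in $\HH^2(M_y)$ are bounded, so they vanish on $A$.
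\end{proof}

\begin{lem}\label{detect}
For $q\le3$, a class in $\QQ^q(G)$ vanishes if its restriction to every $G_y$ vanishes.
\end{lem}

\begin{proof}
Let $Y_p$ be the set of $p$-simplices of $Y$. Let $\mathcal K^{p,q}$ be the space of $G$-invariant continuous functions on $Y_p\times G^{q+1}$, with $Y_p$ discrete, modulo the bounded ones. This is a double complex, and the augmentation induces a map $\QQ^q(G)\to\HH^q(\operatorname{Tot}\mathcal K)$.

This map is injective for $q\le3$. To see this, form the analogous double complex $\mathcal K_\delta$ for $G^\delta$. Its $q$-th row consists of families of cochains on $Y$ indexed by $G\backslash G^{q+1}$, modulo uniformly bounded families. By Lemma \ref{building}, its augmented rows are exact in degrees $p\le2$. Hence $\QQ^q(G^\delta)$ injects into $\HH^q(\operatorname{Tot}\mathcal K_\delta)$ for $q\le3$, and the claim follows from Lemma \ref{transfer}.

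There are finitely many orbits of simplices. So, by (a), the column spectral sequence of $\mathcal K$ has first page
\[
E_1^{p,q}=\bigoplus_{y\in G\backslash Y_p}\QQ^q(G_y),
\]
with differentials given by restriction. The row $q=0$ vanishes. For $q=1,2$, Lemma \ref{stabilizer} and \eqref{steinberg} give $\QQ^q(G_y)=(\Lambda^q\fa^*)^{W_y}$, and restrictions become inclusions. These rows are therefore the complexes of $W$-equivariant simplicial cochains on $\Sigma*\Sigma$ with values in $\Lambda^q\fa^*$. Consequently,
\[
E_2^{p,q}=\big(\HH^p(S^{2r-1};\R)\otimes\Lambda^q\fa^*\big)^W=0\qquad\text{for }p\le2\text{ and }q=1,2.
\]
Thus $\HH^q(\operatorname{Tot}\mathcal K)$ injects into $E_1^{0,q}$ for $q\le3$.
\end{proof}

\subsection{Products of K\"ahler classes and characters}
Let $\gamma$ be a root whose root space $\fg_\gamma$ has dimension one. Then $\fg_{\pm\gamma}$ generate a subgroup $S_\gamma$ locally isomorphic to $\SL_2(\R)$. Let $\kappa_\gamma$ be a generator of $\HH^2(S_\gamma)$. Put $\fa_\gamma=\ker\gamma$ and $H_\gamma=S_\gamma\times\exp\fa_\gamma$. Bounded classes of $H_\gamma$ come from $S_\gamma$, so $\kappa_\gamma\otimes\fa_\gamma^*$ embeds in $\QQ^3(H_\gamma)$.

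\begin{lem}\label{kaehler}
If $\chi\in\fa_\gamma^*$ and $\kappa_\gamma\otimes\chi$ is invariant under the normalizer of $H_\gamma$ in $G$, then $\chi=0$.
\end{lem}

\begin{proof}
For a root $\beta$, a non-zero vector of $\fg_\beta$ and its image under $\theta$ determine a homomorphism $\SL_2(\R)\to G$. Let $n_\beta$ be the image of the rotation by $\pi/2$. It acts on $\fa$ as $s_\beta$. Its square centralizes $\fa$ and acts on $\fg_{\pm\gamma}$ by $(-1)^{\gamma(\beta^\vee)}$.

If $\gamma(\beta^\vee)$ is odd for some $\beta$, then $n_\beta^2$ reverses the orientation of the hyperbolic plane of $S_\gamma$. It sends $\kappa_\gamma\otimes\chi$ to its negative, so $\chi=0$.

Suppose now that $\gamma(\beta^\vee)$ is even for every root $\beta$. If $\beta$ is orthogonal to $\gamma$, then $\gamma\pm\beta$ is not a root. Otherwise the integer
\[
\gamma\big((\gamma\pm\beta)^\vee\big)=\frac{2|\gamma|^2}{|\gamma|^2+|\beta|^2}
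\]
would equal one. Hence $n_\beta$ centralizes $S_\gamma$, and $s_\beta$ fixes $\chi$.

It remains to see that the roots orthogonal to $\gamma$ span $\gamma^\perp$. If a root $\beta$ is neither orthogonal nor proportional to $\gamma$, then $\gamma(\beta^\vee)=\pm2$ and $\beta(\gamma^\vee)=\pm1$. The root $s_\beta\gamma=\gamma\mp2\beta$ is then orthogonal to $\gamma$, and $\beta$ lies in the span of $\gamma$ and $s_\beta\gamma$. Since the roots span $\fa^*$, this proves the claim, and so $\chi=0$.
\end{proof}

\subsection{End of proof of Theorem \ref{low}}
Let $\xi\in\QQ^q(G)$ with $q\le3$. By Lemma \ref{detect}, it suffices to show that $\xi$ vanishes on every $G_y$. Inner automorphisms act trivially on $\QQ^*(G)$. So the restriction of $\xi$ to $A$ is $W$-invariant, and it vanishes by \eqref{steinberg}. By Lemma \ref{stabilizer}, this finishes the proof for $q\le2$.

For $q=3$, it shows that $\xi|_{G_y}$ lies in $\HH^2(M_y)\otimes\fa_y^*$. The space $\HH^2(M_y)$ embeds in $\HH^2(M_y^\circ)$, which has a basis formed by the K\"ahler classes $\kappa_i$ of the non-compact Hermitian simple factors. Write
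\[
\xi|_{G_y}=\sum_i\kappa_i\otimes\chi_i,\qquad\chi_i\in\fa_y^*.
\]
Fix $i$, and let $\gamma$ be a longest root of the $i$-th factor. By the polydisc theorem \cite{Wol}, the space $\fg_\gamma$ has dimension one, and $S_\gamma$ has a holomorphic, totally geodesic disc as an orbit in the symmetric space of that factor. Thus $\kappa_i$ restricts to a non-zero multiple of $\kappa_\gamma$ on $H_\gamma<G_y$, while the other $\kappa_j$ restrict to zero.

It follows that $\xi|_{H_\gamma}$ is a non-zero scalar times $\kappa_\gamma\otimes(\chi_i|_{\fa_\gamma})$. As the restriction of a class of $G$, it is invariant under the normalizer of $H_\gamma$. Lemma \ref{kaehler} gives $\chi_i|_{\fa_\gamma}=0$. Since $\fa_y\subset\fa_\gamma$, we conclude that $\chi_i=0$. Hence $\xi|_{G_y}=0$. \qed

\end{document}
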